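# The Price of Avoiding Grid Search in Linear Moment Inequality Models

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper determines how much precision is lost when uniformly valid inference on a linear functional, bounded by $k$ linear moment inequalities with estimated coefficients, must be carried out in polynomial time. Apart from factors depending on the dimension $d$, test inversion excludes values that violate the inequalities by order $\sqrt{\log k}$ standard errors. We construct a linear programming confidence interval, valid in finite samples without constraint qualifications, that needs order $k\sqrt{\log k}$. Unless $\mathrm{NP}\subseteq\mathrm{BPP}$, no valid polynomial-time procedure can reduce this to $k^{1-\epsilon}$. Under the exponential time hypothesis, reaching $k^{1-\gamma}$ takes time $k^{\Theta(\gamma d)}$, so the cost of a grid cannot be avoided. For weakly correlated moments the exact exponent of $k$ is $1/2$, and the lower bound already holds in heteroskedastic linear instrumental variables models.

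## 1 Introduction

The standard route to a uniformly valid confidence set in a moment inequality model is to test each point of the parameter space and keep those not rejected. The cost of this search is exponential in the dimension. When the moments are linear, the identified bounds are values of linear programs, and one may hope that inference is no harder than linear programming. This hope is realized when only the intercepts are estimated. When the slopes are also estimated, fast procedures add a regularity condition or accept a wider interval. Cho and Russell (2024), for instance, bootstrap randomly perturbed linear programs and obtain an interval that converges to an outer set.

This paper shows that some concession is unavoidable, and determines its size as a function of the number $k$ of inequalities. We measure precision by a procedure's *tolerance*: the number of standard errors by which a value must violate the inequalities before it is reliably excluded. The square of the tolerance is a multiplier on the required sample size. The table summarizes the results, omitting factors polynomial in $d$ and $\log n$.

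| | Test inversion | Best polynomial-time procedure |
|---|---|---|
| Arbitrary correlation | $\sqrt{\log k}$ | $k^{1\pm o(1)}$ |
| Weakly correlated moments | $\sqrt{\log k}$ | $k^{1/2\pm o(1)}$ |

The upper bound in the first row comes from a new confidence interval (Theorems 1 and 2). Each endpoint is found by bisection on one linear program. The interval is valid in finite samples, with no restriction on the rank, interior or multipliers of the population program. In every dimension, its guarantee is within a factor of order $k\sqrt{\log k}$ of the guarantee for test inversion. When the population solution is unique, the loss disappears asymptotically (Proposition 1).

The lower bound applies to every valid procedure, however constructed (Theorem 3). It holds for bounded data, a cubical parameter space, variances bounded away from zero and correlation matrices with eigenvalues at least $1/2$. We also determine how much computation buys back the loss: tolerance $k^{1-\gamma}$ requires time $k^{\Omega(\gamma d)}$, and an adaptive grid attains it, up to logarithms, in time $k^{\gamma d+O(1)}$ (Theorems 3 and 4). The second row, which covers conditional moment models with a discrete instrument, is Theorem 5.

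The lower bounds are worst-case statements and rest on standard complexity hypotheses. The exponents of $k$ are sharp. We do not claim that the factors depending on $d$ are.

### 1.1 Related Literature

Our benchmark is the studentized test of Andrews and Soares (2010), with the type of critical value used for many inequalities by Chernozhukov, Chetverikov and Kato (2019). Subvector procedures include Bugni, Canay and Shi (2017), Belloni, Bugni and Chernozhukov (2018) and Kaido, Molinari and Stoye (2019). With estimated slopes, these involve nonconvex optimization. For known slopes, tractable tests are given by Andrews, Roth and Pakes (2023), Cox and Shi (2023) and Fang et al. (2023).

With estimated slopes, Gafarov (2025) uses a constraint qualification, and Cox, Shi and Shimizu (2025) use a stable rank condition. Goff and Mbakop (2025) and Voronin (2025) bound a condition number. Bai et al. (2026) allow growing dimensions, and check an inequality at the vertices of a known polyhedron. Budanova and Mbakop (2026) obtain uniform validity on a bounded parameter space by solving a nonconvex program in each bootstrap draw, and ask for a tractable and less conservative alternative. Our results describe what such an alternative can achieve as $k$ grows.

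Gautier and Rose (2022) observe that computing self-normalized confidence sets exactly is NP-hard, and propose semidefinite relaxations. Poljak and Rohn (1993) prove a related hardness result for interval matrices. Such results concern one particular set, and leave open that a different valid set is both short and easy to compute. Computational lower bounds over all procedures have been developed for sparse problems by Berthet and Rigollet (2013) and Zhang, Wainwright and Jordan (2014). We know of none for moment inequality inference.

Several of our tools are borrowed. The linear program is a lift-and-project relaxation in the sense of Balas, Ceria and Cornuéjols (1993), and we analyze it with the plank theorem of Ball (1991). A factor linear in the problem size also appears in the bound of Rump (1999) on the componentwise distance to singularity, and Zhang (2026) applies the plank theorem to a related conjecture of Rump. The grouping device in our reduction follows Chen et al. (2006).

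Section 2 describes the problem and the procedure. Section 3 states the main results, Section 4 discusses practical matters, and Section 5 concludes. Proofs are in Appendix A.

**Notation:** $\mathbb P_n$ is the empirical distribution. An affine function of $\theta$ is extended to a linear function of $(\theta,\lambda)\in\mathbb R^{d+1}$ by multiplying its intercept by $\lambda$. Standard deviations of affine functions then become seminorms on $\mathbb R^{d+1}$. The norm $\|\cdot\|$ is Euclidean.

## 2 Overview

The parameter $\theta\in\mathbb R^d$ lies in a known polytope $\Theta=\{\theta:A\theta\le A_0\}$ and satisfies
$$\mu_j(\theta):=E_P[m_j(W,\theta)]\le0,\qquad m_j(W,\theta)=a_j(W)^\top(\theta,1),\qquad j=1,\dots,k.$$
The constraints defining $\Theta$ are not counted in $k$. The functional of interest is $\theta_1$. A bounded linear functional with estimated coefficients can be reduced to this case by adding one coordinate and two inequalities.

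Let $\sigma_j(\theta)$ be the standard deviation of $m_j(W,\theta)$, and let $\bar m_j$ and $\hat\sigma_j$ be the sample analogs of $\mu_j$ and $\sigma_j$. For $t\ge0$ define
$$\Theta_I(P,t):=\{\theta\in\Theta:\mu_j(\theta)\le t\sigma_j(\theta)\ \text{for all }j\},\qquad \Psi_I(P,t):=\operatorname{conv}\{\theta_1:\theta\in\Theta_I(P,t)\}.$$
The identified set is $\Psi_I(P):=\Psi_I(P,0)$. Test inversion with critical value $\kappa$ reports
$$T_n(\kappa):=\Psi_I(\mathbb P_n,\kappa/\sqrt n).$$
Since $\hat\sigma_j$ is convex, the constraints $\bar m_j\le\kappa\hat\sigma_j/\sqrt n$ generally define a nonconvex set. This is the source of the difficulty.

**Example 1 (Known slopes).** If only the intercepts are random, $\hat\sigma_j$ does not depend on $\theta$. The endpoints of $T_n(\kappa)$ then solve linear programs.

**Example 2 (Instrumental variables).** Let $Y=X^\top\theta+e$ with $E[e\mid Z]=0$ and $Z$ discrete. The moments are $\pm\mathbb 1\{Z=j\}(Y-X^\top\theta)$, with $Y$ replaced by its bounds if it is interval-valued. The slopes are estimated. Under heteroskedasticity, different moments are precise at different values of $\theta$.

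Our procedure replaces $\hat\sigma_j$ by a sum of absolute values of bootstrap draws, and then relaxes the choice of sign in each absolute value.

**Step 1:** Choose a pilot $\hat\theta$, which may be any function of the data. Set $B=\lceil10\log(2kn)\rceil$ and draw independent uniform vectors $\xi_1,\dots,\xi_B\in\{\pm1\}^n$.

**Step 2:** Let $e_j(\theta)\in\mathbb R^n$ have entries $(m_j(W_s,\theta)-\bar m_j(\theta))/\sqrt n$, so that $\|e_j(\theta)\|=\hat\sigma_j(\theta)$. Let $u_j$ be the unit vector along $e_j(\hat\theta)$, or zero if $e_j(\hat\theta)=0$. Put $\Pi_j=I-u_ju_j^\top$ and
$$\ell_{j0}:=u_j^\top e_j,\qquad \ell_{jb}:=\frac4B\,\xi_b^\top\Pi_je_j\quad(1\le b\le B),\qquad S_j:=\sum_{b=0}^B|\ell_{jb}|.$$

**Step 3:** Put $\tau=\kappa/\sqrt n$. For a polytope $D\subseteq\Theta$, let $\mathcal C$ be the polyhedral cone of vectors $z=(\theta,\lambda,t)$ such that $\lambda\ge0$, $(\theta,\lambda)$ satisfies the homogenized inequalities of $D$, and
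$$t_{jb}\ge|\ell_{jb}(\theta,\lambda)|,\qquad \bar m_j(\theta,\lambda)\le\tau\sum_bt_{jb}\qquad\text{for all }j,b.$$
The program $\mathrm{LP}(D)$ asks for $z\in\mathcal C$ with $\lambda=1$ and, for every pair $(j,b)$, a decomposition
$$z=z_{jb}^++z_{jb}^-,\qquad z_{jb}^\pm\in\mathcal C,\qquad t_{jb}(z_{jb}^\pm)=\pm\ell_{jb}(z_{jb}^\pm).\tag{1}$$

**Step 4:** Let $C_n(\kappa)$ be the set of $\psi$ for which both $\mathrm{LP}(\Theta\cap\{\theta_1\ge\psi\})$ and $\mathrm{LP}(\Theta\cap\{\theta_1\le\psi\})$ are feasible. The two programs may use different pilots.

**Remark 1.** Feasibility of each program is monotone in $\psi$. Hence $C_n(\kappa)$ is an interval, and bisection locates its endpoints. In Example 1 it equals $T_n(\kappa)$.

**Remark 2.** Square roots enter only through $\tau$ and the scalars multiplying each $\ell_{jb}$. Rounding these up to rationals with relative error $1/n$ preserves validity and changes the constant in Theorem 1(ii) by at most a factor $(1+1/n)^2$. Membership in $C_n(\kappa)$ is therefore decided in polynomial time for rational data.

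The following picture explains the factor $k$. Moment $j$ is especially informative on a thin slab where its variance is small. A polytope can be covered by $k$ slabs of relative width about $1/k$, and deciding whether given slabs cover it is hard. Test inversion can exploit such a cover, but a valid fast procedure cannot, because it cannot rule out an uncovered point. In the other direction, the plank theorem says that $k$ much thinner slabs cannot cover a symmetric convex body. The decompositions (1) supply such a body.

## 3 Methodology

### 3.1 Main Assumptions

**Assumption 1.** (i) $\Theta$ is nonempty and bounded. (ii) $W_1,\dots,W_n$ are i.i.d. with distribution $P$. (iii) Each $\operatorname{Var}_P(a_j(W))$ has rank at most $r$, where $r\ge1$. (iv) For each $j$ and each $v$ with $\operatorname{Var}_P(v^\top a_j)=1$,
$$E_P\exp\{(v^\top(a_j-E_Pa_j))^2/K^2\}\le2.$$

Write $\mathcal P(r,K)$ for this class. Part (iii) always holds with $r=d+1$. The constant $K$ affects only the minimal sample size, and the procedure uses neither $r$ nor $K$. Variances may vanish, and dependence across moments is unrestricted.

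Let $\Lambda_P\in[1,\infty]$ be the smallest constant with $\max_\Theta\sigma_j\le\Lambda_P\min_\Theta\sigma_j$ for all $j$, and let $\hat\Lambda$ be its sample analog. Fix $\alpha\in(0,1/2)$ and put $\rho=\log(4k/\alpha)$.

**Definition 1.** A confidence set is *valid* on a class if, for every $P$ in the class, it contains each $\psi\in\Psi_I(P)$ with probability at least $1-\alpha$. It has *tolerance* $F$ if it excludes each $\psi\notin\Psi_I(P,F/\sqrt n)$ with probability at least $1-\alpha$.

### 3.2 Approximating Test Inversion

The first result is deterministic.

**Lemma 1.** *Suppose $|\ell_{jb}|\le\beta_{jb}\hat\sigma_j$ on $\mathbb R^{d+1}$, with $\beta_{j0}=1$ and $\sum_b\beta_{jb}\le\Gamma$ for every $j$. Let $q\ge1$ bound the number of $j$ for which some $\ell_{jb}$ takes both signs on $D$.*

*(i) If some $\theta\in D$ has $\bar m_j(\theta)\le\tau S_j(\theta)$ for all $j$, then $\mathrm{LP}(D)$ is feasible.*

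*(ii) If $\mathrm{LP}(D)$ is feasible, then $D$ meets $\Theta_I(\mathbb P_n,\ \Gamma\min\{3q,\hat\Lambda\}\,\tau)$.*

The bootstrap draws make $S_j$ an upper bound for $\hat\sigma_j$ at any given point, while keeping $\Gamma$ of order $\sqrt r$. This yields a comparison that holds sample by sample.

**Theorem 1.** *Let Assumption 1(i)–(iii) hold and let $\kappa\ge0$. Conditional on almost every sample:*

*(i) each $\theta\in\Theta_I(\mathbb P_n,\kappa/\sqrt n)$ has $\theta_1\in C_n(\kappa)$ with probability at least $1-1/n$;*

*(ii) with probability at least $1-1/n$, $\;C_n(\kappa)\subseteq T_n\big(9\sqrt r\min\{3k,\hat\Lambda\}\,\kappa\big)$.*

Thus the interval inherits validity from any critical value that is valid for the underlying test. The next result gives one choice.

**Theorem 2.** *There are absolute constants $C_0,C_1$ with the following property. Let $\kappa=2\sqrt\rho$ and $n\ge\max\{2/\alpha,\ C_0K^6(r+\rho)\}$. Then:*

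*(i) $T_n(\kappa)$ and $C_n(\kappa)$ are valid on $\mathcal P(r,K)$;*

*(ii) for every $P\in\mathcal P(r,K)$, with probability at least $1-\alpha$,*
$$T_n(\kappa)\subseteq\Psi_I\Big(P,\ C_1\sqrt{\tfrac{r+\rho}n}\Big),\qquad C_n(\kappa)\subseteq\Psi_I\Big(P,\ C_1\min\{k,\Lambda_P\}\sqrt{\tfrac{r\rho}n}\Big).$$

The ratio of the two tolerances is at most $\min\{k,\Lambda_P\}\sqrt\rho$. We now show that the factor $\min\{k,\Lambda_P\}$ cannot be appreciably improved.

### 3.3 The Limits of Fast Procedures

A *procedure* is a randomized algorithm that receives $\Theta$, the sample and a rational $\psi$, and decides whether $\psi$ lies in its confidence set. This includes any algorithm that reports endpoints. To strengthen the lower bound, we require validity only asymptotically, and only on a well-behaved class.

**Definition 2.** A design is *regular* if:

- $\Theta=[-1,1]^d$, $d\le k$ and $n=k^4$;
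- $P\in\mathcal P(2,3)$, and each $a_j(W)$ has integer entries bounded by $k$ in absolute value;
- at every $\theta\in\Theta$, the moments have variances at least $1$ and a correlation matrix with eigenvalues at least $1/2$;
- $\Lambda_P\le k$, and $\mu_j(\theta)\le-1/2$ for all $j$ whenever $\theta\in\Theta$ has $\theta_1=-1$.

A procedure is *weakly valid* on a class of designs if its smallest coverage probability, over designs with $k$ moments and over $\psi\in\Psi_I(P)$, has limit inferior at least $1-\alpha$ as $k\to\infty$.

A procedure *overshoots by $F(k)$* if, for every $\eta>0$, there are regular designs with arbitrarily large $k$ such that
$$\Psi_I(P)=[-1,0],\qquad \Psi_I(P,t)\subseteq[-1,2t]\ \text{ for all }t\ge0,$$
and some fixed $\psi\ge F(k)/\sqrt n$ lies in its confidence set with probability at least $1-\alpha-\eta$. Its power against $\psi$ then barely exceeds its level, and it does not have tolerance $F(k)/3$. In the same designs, Theorem 2 places the upper endpoint of test inversion below a constant times $\sqrt{\log k/n}$.

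We use the randomized exponential time hypothesis in the following form, which follows from the version for 3-SAT by Impagliazzo, Paturi and Zane (2001).

**(ETH)** For some $\delta_0>0$, no bounded-error randomized algorithm decides 3-colorability of graphs on $v$ vertices in time $O(2^{\delta_0v})$.

**Theorem 3.** *Consider a procedure that is weakly valid on regular designs.*

*(i) If it runs in polynomial time and $\mathrm{NP}\not\subseteq\mathrm{BPP}$, then for every $\epsilon\in(0,1)$ it overshoots by $k^{1-\epsilon}$, on designs with $d\le k^\epsilon$.*

*(ii) If it runs in polynomial time and (ETH) holds, it overshoots by $k/(\log k)^5$.*

*(iii) Assume (ETH), and fix $d\ge3$ and $\gamma\in(0,1)$. If it runs in time $O(k^p)$ on regular designs of dimension $d$, with $0\le p\le\delta_0\gamma d/26-6$, then it overshoots by $k^{1-\gamma}$ in that dimension.*

Parts (i) and (ii) show that $C_n$ is optimal among polynomial-time procedures, up to a factor $k^\epsilon$ and up to logarithms respectively. The difficulty does not come from identification. In the hard designs every population inequality reads $\theta_1\le0$. The optimum is attained on a flat face with more binding constraints than parameters, which are the two irregularities that the perturbation of Cho and Russell (2024) removes.

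Part (iii) says that any polynomial improvement forces the exponent of the running time to grow linearly with the dimension, as it does for a grid. An adaptive grid matches this.

**Theorem 4.** *Fix $d$ and $\gamma\in(0,1]$. Under the conditions of Theorem 2, there is a valid procedure with tolerance $C_1k^{1-\gamma}\sqrt{r\rho}$ that solves $O_d(k^{\gamma d}\log^{2d}(kn))$ programs $\mathrm{LP}(D)$ for each $\psi$. On regular designs its expected running time is $O_d(k^{\gamma d+C})$, where $C$ is an absolute constant.*

### 3.4 Weakly Correlated Moments

The designs behind Theorem 3 contain large groups of moments that share a common shock. Without such shocks, averaging across moments helps and the exponent changes.

**Assumption 2.** $\Theta=[-1,1]^d$ with $d\ge2$. There are known $L,\chi\ge1$ such that, for all $j$ and $\theta\in\Theta$, $E_P\|a_j(W)\|_1^2\le L^2$, $\sigma_j(\theta)\ge1/L$, and the correlation matrix of the moments has eigenvalues at most $\chi$.

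The eigenvalue bound holds with $\chi=4$ in Example 2 if no value of $Z$ has probability above $1/2$. Indeed, at most two moments are nonzero for any observation, and $E_Pm_j^2\le2\sigma_j^2$.

**Theorem 5.** *(i) There is a polynomial $R_\alpha$ such that the following holds if $n\ge\max\{k,\ C_0K^6(r+\rho),\ R_\alpha(d,\log(nL))\}$. Under Assumptions 1 and 2, some polynomial-time procedure is valid and has tolerance $\sqrt{k\chi}\,R_\alpha(d,\log(nL))$.*

*(ii) Consider the designs of Example 2, with $Y$ observed and $n=k^4$, that satisfy Assumptions 1 and 2 with $r=3$, $K=3\sqrt k$, $L=k$ and $\chi=4$. Suppose $\mathrm{NP}\not\subseteq\mathrm{BPP}$, and take any polynomial-time procedure that is weakly valid on this class. For all $\epsilon,\eta\in(0,1)$ there are such designs, with arbitrarily large $k$ and $d\le k^\epsilon$, in which $\Psi_I(P)=\{0\}$ and some $\psi\notin\Psi_I(P,k^{1/2-\epsilon}/\sqrt n)$ is covered with probability at least $1-\alpha-\eta$.*

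Theorem 2 applies to the designs in part (ii), so test inversion still has tolerance $O(\sqrt{\log k})$ there. Subvector inference that is robust to weak instruments and heteroskedasticity therefore carries a computational price, even for a point-identified coefficient.

## 4 Practical Considerations

### 4.1 When the Price Is Not Paid

By Lemma 1, the loss is small when few of the $\ell_{jb}$ change sign, or when the variances change little over $\Theta$. It also disappears asymptotically when the population program has a unique solution.

**Proposition 1.** *Fix the model, $\kappa>0$ and $P\in\mathcal P(r,K)$. Suppose $\theta^*$ is the unique maximizer of $\theta_1$ over $\Theta_I(P,0)$, every $\sigma_j(\theta^*)$ is positive, and the pilot for the upper endpoint converges in probability to $\theta^*$. Then for every $\epsilon>0$ and every sequence $\psi_n\to\theta_1^*$,*
$$\Pr\big(\psi_n\in C_n(\kappa)\ \text{ and }\ \psi_n>\sup T_n((1+\epsilon)\kappa)\big)\to0.$$

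No constraint qualification is needed. One consistent pilot maximizes $\theta_1$ over $\Theta$ subject to $\bar m_j(\theta)\le n^{-1/4}$ for all $j$. A poor pilot affects neither validity nor the guarantee in Theorem 2.

### 4.2 On the Size of the Program

The program $\mathrm{LP}(D)$ has $O(kB(d+kB))$ variables, which is linear in $d$ and nearly quadratic in $k$. An absolute value whose sign is known on $D$ can be substituted out. The critical value in Theorem 2 is conservative, and Theorem 1 permits any sharper valid one. The procedure in Theorem 5(i) is meant only to identify the exponent. We report no simulations.

## 5 Conclusion

With estimated slopes, uniform validity, polynomial running time and the precision of test inversion cannot be combined as the number of inequalities grows. Polynomial time costs a factor $k^{1\pm o(1)}$ in general and $k^{1/2\pm o(1)}$ for weakly correlated moments. A linear program attains the first bound, and improving on it by a power of $k$ requires a running time comparable to that of a grid. The sharp joint dependence on $k$ and $d$ remains open.

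## Appendix A: Proofs

### A.1 Preliminary Results

Theorem 2′ of Ball (1991) states the following. If a square matrix $M$ has unit diagonal, $c$ is any vector, and $\pi_j\ge0$ satisfy $\sum_j\pi_j\le1$, then some $x$ with $\|x\|_1\le1$ has $|(Mx)_j-c_j|\ge\pi_j$ for all $j$.

Dividing each row by its diagonal entry gives the form we use. For affine functions $\varphi_j$, vectors $v_j$ and a point $y$, some $x$ with $\|x\|_1\le1$ satisfies
$$\Big|\varphi_j\Big(y+\sum_ix_iv_i\Big)\Big|\ge\pi_j\,|\varphi_j(y+v_j)-\varphi_j(y)|\qquad\text{for all }j.\tag{2}$$
Indices whose right side vanishes are simply discarded.

**Lemma A.1.** *There is an absolute constant $C$ such that the following hold for $P\in\mathcal P(r,K)$, $x\ge1$ and $n\ge CK^6x$.*

*(a) For fixed $j$ and $\theta$, $\Pr(\bar m_j(\theta)-\mu_j(\theta)>2\hat\sigma_j(\theta)\sqrt{x/n})\le2e^{-x}$.*

*(b) With probability at least $1-2k9^re^{-x}$, for all $j$ and everywhere on $\mathbb R^{d+1}$,*
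$$|\bar m_j-\mu_j|\le2\sigma_j\sqrt{x/n},\qquad \tfrac12\sigma_j^2\le\hat\sigma_j^2\le\tfrac54\sigma_j^2.$$

*Proof.* Directions with zero variance are almost surely constant and can be ignored. Let $Y$ be a centered, standardized linear function of $a_j(W)$. Assumption 1(iv) forces $K\ge1$, and gives $E|Y|^i\le\frac{i!}2(4K^3)^{i-2}$ for $i\ge3$ and $EY^{2i}\le2K^{2i}i!$ for $i\ge1$. By Bernstein's inequality (Boucheron, Lugosi and Massart, 2013, Theorem 2.10), for large $C$ each of the events
$$\bar Y\le\tfrac32\sqrt{x/n},\qquad |\overline{Y^2}-1|\le\tfrac18$$
fails with probability at most $e^{-x}$. If both hold and $\bar Y>0$, the sample variance of $Y$ is at least $\frac78-\frac{9x}{4n}\ge\frac9{16}$. This proves (a).

For (b), the standardized directions form a sphere in a space of dimension at most $r$. Apply the two bounds on a $\frac14$-net of at most $9^r$ points. Passing from the net to the sphere multiplies the bound for a linear form by at most $\frac43$, and that for a quadratic form by at most $2$. Hence $|\bar Y|\le2\sqrt{x/n}$ and $|\overline{Y^2}-1|\le\frac14$ in every direction, which gives (b). ∎

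### A.2 Proof of Lemma 1

For (i), take $z=(\theta,1,(|\ell_{jb}(\theta)|)_{j,b})$. In each decomposition, let one piece be $z$ and the other zero, according to the sign of $\ell_{jb}(\theta)$.

For (ii), let $z$ be feasible. Since $\Theta$ is bounded, the $(\theta,\lambda)$-part of any element of $\mathcal C$ is a nonnegative multiple of a point of $D\times\{1\}$. By (1),
$$t_{jb}(z)=|\ell_{jb}(z_{jb}^+)|+|\ell_{jb}(z_{jb}^-)|\le\beta_{jb}\max_\Theta\hat\sigma_j.\tag{3}$$
So the $\theta$-part of $z$ satisfies $\bar m_j\le\tau\Gamma\hat\Lambda\hat\sigma_j$ for all $j$. This is the bound involving $\hat\Lambda$.

For the other bound, note from (3) that $t_{jb}(z)=0$ whenever $\beta_{jb}=0$. Among the remaining $b$, choose one that maximizes $t_{jb}(z)/\beta_{jb}$. Write $t_j=t_{jb}(z)$, $\beta_j$, $\ell_j$ and $z_j^\pm$ for the corresponding objects. Then
$$\sum_bt_{jb}(z)\le\Gamma t_j/\beta_j.$$

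Put $v_j=z_j^+-z_j^-$. By (1), $\ell_j(v_j)=t_j$ and $z\pm v_j=2z_j^\pm\in\mathcal C$. Let $J$ be the set of $j$ for which $\ell_j$ takes both signs on $D$, so $|J|\le q$. Apply (2) to the vectors $v_j/2$, $j\in J$, with weights $1/q$. We obtain $v=\sum_{j\in J}x_jv_j$ with $\|x\|_1\le1$ such that $z'=z+v/2$ satisfies
$$|\ell_j(z')|\ge t_j/(2q)\qquad\text{for }j\in J.\tag{4}$$

By convexity $z\pm v\in\mathcal C$. Hence $z'\in\mathcal C$, and every linear function $f$ that is nonnegative on $\mathcal C$ satisfies
$$\tfrac12f(z)\le f(z')\le\tfrac32f(z).\tag{5}$$

If $j\notin J$, then $\ell_j$ has one sign on $\mathcal C$, say nonnegative. Condition (1) forces $\ell_j(z_j^-)=0$, so $t_j=\ell_j(z)$, and (5) gives $\ell_j(z')\ge t_j/2$. Thus (4) holds for every $j$. Applying (5) to the coordinates $t_{jb}$,
$$\bar m_j(z')\le\tfrac32\tau\sum_bt_{jb}(z)\le\tfrac32\tau\Gamma\frac{t_j}{\beta_j}\le3q\Gamma\tau\frac{|\ell_j(z')|}{\beta_j}\le3q\Gamma\tau\,\hat\sigma_j(z').$$
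Finally $\lambda(z')\ge\frac12$ by (5). Dividing by $\lambda(z')$ gives the required point of $D$. ∎

### A.3 Proofs of Theorems 1, 2 and 4

*Proof of Theorem 1.* Condition on the sample. Fix $\theta$, $j$ and one of the two pilots, and let $w=\Pi_je_j(\theta)$. The variables $X_b=|\xi_b^\top w|$ satisfy $EX_b^2=\|w\|^2$ and, by Szarek (1976), $EX_b\ge\|w\|/\sqrt2$.

For i.i.d. nonnegative variables, Maurer (2003) gives $\Pr(\bar X\le EX-s)\le\exp(-Bs^2/(2EX^2))$. Since $(1/\sqrt2-1/4)^2/2>1/10$, we have $4\bar X\ge\|w\|$ with probability at least $1-e^{-B/10}$. On that event
$$\hat\sigma_j(\theta)\le|\ell_{j0}(\theta)|+\|w\|\le S_j(\theta).$$
A union bound over $j$ and the two pilots costs $2ke^{-B/10}\le1/n$. Part (i) now follows from Lemma 1(i).

For (ii), let $Q_j$ be the orthogonal projection onto the range of $e_j$, whose dimension is at most $r$ almost surely. We may take $\beta_{jb}=(4/B)\|Q_j\Pi_j\xi_b\|$ for $b\ge1$. The function $f=B^{-1}\sum_{b\ge1}\|Q_j\Pi_j\xi_b\|$ is convex and $B^{-1/2}$-Lipschitz in the multipliers, and $Ef\le\sqrt r$.

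Concentration for convex Lipschitz functions (Boucheron, Lugosi and Massart, 2013, Theorem 6.10) gives $\Pr(f>\sqrt r+1)\le e^{-B/8}$. With probability at least $1-1/n$ we can therefore take $\Gamma=9\sqrt r$ for both pilots. Apply Lemma 1(ii) with $q=k$ to both programs. ∎

*Proof of Theorem 2.* Let $\theta\in\Theta_I(P,0)$. By Lemma A.1(a) with $x=\rho$, we have $\theta\in\Theta_I(\mathbb P_n,\kappa/\sqrt n)$ with probability at least $1-\alpha/2$. Theorem 1(i) and $1/n\le\alpha/2$ give (i).

With $x=3r+\rho$, the event in Lemma A.1(b) has probability at least $1-\alpha/2$. On it, $\hat\Lambda\le2\Lambda_P$ and, for all $\kappa'\ge0$,
$$T_n(\kappa')\subseteq\Psi_I\big(P,(2\kappa'+2\sqrt x)/\sqrt n\big).$$
Combining this with Theorem 1(ii) and $x\le4r\rho$ gives (ii). ∎

*Proof of Theorem 4.* We use the cutting lemma (Clarkson, 1987; Matoušek, 2002, Chapter 6). Given hyperplanes in $\mathbb R^d$ and $s\ge2$, a box can be covered by $O_d((s\log s)^d)$ simplices, the interior of each meeting at most a fraction $1/s$ of the hyperplanes.

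The simplices are obtained by triangulating the arrangement formed by the facets of the box and a random sample of the hyperplanes, and resampling until the property holds. Their vertices thus have polynomial bit length. The expected time is $O_d((s\log s)^d)$ times a fixed polynomial in the input size.

Apply this to a box containing $\Theta$ and the hyperplanes $\{\ell_{jb}=0\}$, with $s=(B+1)k^\gamma$. In Step 4, replace each $\mathrm{LP}(D)$ by the programs $\mathrm{LP}(D\cap\Delta)$ over the simplices $\Delta$, and accept if any is feasible. Each point of $D$ lies in some simplex, so the proof of validity is unchanged. Lemma 1(ii) now applies with $q=k^{1-\gamma}$, and the proof of Theorem 2(ii) gives the stated tolerance. ∎

### A.4 Proof of Theorem 3

We first encode graph coloring as a question about covering a cube by slabs.

**Lemma A.2.** *Given a graph on $v$ vertices and an integer $N\ge2$, put $G=3^{\lceil v/N\rceil}$ and $H=2N^2G^2$. In time $H\cdot\mathrm{poly}(v,N)$ one can construct affine functions $f_1,\dots,f_H$ with integer coefficients, bounded in absolute value by $2G^2$ on $[-1,1]^N$, such that:*

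*(a) if the graph is 3-colorable, some $x^*\in[-1,1]^N$ has $|f_h(x^*)|\ge2$ for all $h$;*

*(b) otherwise, every $x\in[-1,1]^N$ has $|f_h(x)|\le1$ for some $h$.*

*Proof.* Add isolated vertices and split the vertices into $N$ groups of size $\lceil v/N\rceil$. Label the colorings of each group by $0,\dots,G-1$. Put $\tilde x_s=(G-1)(1+x_s)/2\in[0,G-1]$, which has integer coefficients because $G$ is odd. Let $R=2(G+1)$. We use two kinds of functions.

- For each group $s$ and each integer $i\in[0,R(G-1)]$ at distance at least $2$ from $R\mathbb Z$, take $R\tilde x_s-i$.
- For each pair of groups $s<s'$ and each pair of colorings $(y,y')$ that makes some edge within their union monochromatic, take $2(\tilde x_s-y)+2G(\tilde x_{s'}-y')$.

There are at most $NRG+N^2G^2/2\le H$ functions, and we repeat some to reach exactly $H$. Each is bounded by $2(G^2-1)$.

In case (a), let $\tilde x$ list the labels of a proper coloring. Functions of the first kind have absolute value at least $2$ by construction. Those of the second kind are even integers, and are nonzero by uniqueness of base-$G$ expansions.

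In case (b), suppose some $R\tilde x_s$ is at distance at least $1$ from $R\mathbb Z$. Then it is within $1$ of an admissible $i$. Otherwise each $\tilde x_s$ is within $1/R$ of a label $y_s$. These labels do not form a proper coloring, so some function of the second kind has absolute value at most $2(1+G)/R=1$. ∎

**The design.** Take an integer $M\ge1$, and set $d=N+1$ and $\theta=(\theta_1,x)$. Index the moments by $j=(h,i)$, with $h\le H$ and $i\in\{-M,\dots,M\}$. Thus $k=H(2M+1)$, and we take $n=k^4$. Define
$$g_j(x)=Mf_h(x)-i,\qquad m_j(W,\theta)=\theta_1-(U_h+V_j)\,g_j(x)+V_j',$$
where $U_h,V_j,V_j'$ are independent random signs. The $V_j$ and $V_j'$ are always fair, and under $P$ so are the $U_h$. Put
$$\delta=\frac1{H\sqrt n},\qquad \psi=M\delta\in(0,1].$$
Since $k\le3HM$,
$$\psi\ge\frac k{3H^2\sqrt n}.\tag{6}$$

The design is regular whenever $|EU_h|\le\delta$ for all $h$. To see this, note first that $|g_j|\le3G^2M$ on the cube and $k\ge16G^2M$. These give the bounds on the entries and on $\Lambda_P$. They also give $\mu_j\le\theta_1+\delta k\le-1/2$ when $\theta_1=-1$.

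The covariance matrix of the moments dominates $\operatorname{diag}(1+g_j^2)$, while $\sigma_j^2\le1+2g_j^2$. This gives the conditions on variances and correlations. Finally, a standardized linear function of $a_j(W)$ is a combination of $U_h-EU_h+V_j$ and $V_j'$, and is bounded by $2.2$. Hence $r=2$ and $K=3$ are admissible.

**Non-colorable graphs.** Under $P$ we have $\mu_j(\theta)=\theta_1$, so $\Psi_I(P)=[-1,0]$. By Lemma A.2(b), each $x$ has $|Mf_h(x)|\le M$ for some $h$. Hence $|g_j(x)|\le1/2$ for some $j$, and for that $j$ we have $\sigma_j(\theta)^2\le3/2$. Therefore $\Psi_I(P,t)\subseteq[-1,2t]$.

**Colorable graphs.** Let $Q$ be the distribution with $E_QU_h=\delta\operatorname{sign}f_h(x^*)$. By Lemma A.2(a), $\operatorname{sign}(f_h(x^*))\,g_j(x^*)\ge2M-M=M$. Hence
$$E_Qm_j(W,(\psi,x^*))\le\psi-\delta M=0\qquad\text{for all }j,$$
so $\psi\in\Psi_I(Q)$.

A sign with mean $\pm\delta$ has Kullback–Leibler divergence at most $\delta^2$ from a fair sign. The divergence between the two samples is therefore at most $nH\delta^2=1/H$. By Pinsker's inequality their total variation distance is at most $H^{-1/2}$. Weak validity at $Q$ implies that, as $H\to\infty$, the procedure covers $\psi$ under $P$ with probability at least $1-\alpha-o(1)$, uniformly over colorable graphs.

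**The reduction.** A sample from $P$ is generated with fair coins and requires no knowledge of a coloring. Fix $\eta>0$, and choose $N$ and $M$ as functions of $v$ with $H\to\infty$. Suppose that, for all but finitely many non-colorable graphs, $\psi$ is covered under $P$ with probability below $1-\alpha-\eta$. Then a constant number of runs on simulated samples decides 3-colorability with bounded error.

In each case below, this contradicts the stated hypothesis. So infinitely many non-colorable graphs have coverage at least $1-\alpha-\eta$, and by (6) the procedure overshoots by $k/(3H^2)$.

(i) Take $N=v$ and $M=v^{\lceil5/\epsilon\rceil}$. Then $H=18v^2$, $H^2=o(k^\epsilon)$ and $d\le k^\epsilon$ for large $v$. The reduction runs in polynomial time.

(ii) Take $N=v$ and $M=2^{\lceil v^{5/6}\rceil}$. Then $H^2=o((\log k)^5)$, and the reduction runs in time $2^{o(v)}$.

(iii) Take $N=d-1$ and $M=G^{\lceil5/\gamma\rceil}$. Then $H^2=O_d(G^4)=o(k^\gamma)$ and $k=O_d(G^{8/\gamma})$. The design and the sample are generated in time $O_d(k^6)$. Since $G\le3^{1+2v/d}$, the total time is
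$$O_d(k^{p+6})=O\big(2^{26(p+6)v/(\gamma d)}\big)=O(2^{\delta_0v}).\qquad∎$$

### A.5 Proof of Theorem 5

**Part (i).** Reject any $\psi\notin[-1,1]$. Otherwise put $\zeta=1/(nL^2)$ and $D=\{\theta\in\Theta:|\theta_1-\psi|\le\zeta\}$.

We use the shallow-cut ellipsoid method (Grötschel, Lovász and Schrijver, 1988, Section 3.3), started from a ball containing $\Theta$. At each step it presents a rational ellipsoid $E$ and receives a nonzero rational vector $g$. Let $E'$ be $E$ shrunk about its center by the factor $d+1$. The next ellipsoid contains $\{\theta\in E:g^\top\theta\le\max_{y\in E'}g^\top y\}$. The volume falls below $\zeta^d$ within $T_0$ steps, where $T_0$ is polynomial in $d$ and $\log(1/\zeta)$, and the method runs in polynomial time.

*First half of the sample.* Compute $\bar m_j$ and $\hat\sigma_j$ from $\lceil n/2\rceil$ observations. Gaussian elimination writes $\hat\sigma_j^2=\sum_ic_i\phi_i^2$, with at most $d+1$ rational linear forms $\phi_i$ and rational $c_i>0$. Put $N_j=2\sum_i\tilde c_i|\phi_i|$, with rational $\tilde c_i\in[\sqrt{c_i},2\sqrt{c_i}]$.

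By Lemma A.1(b), enlarging $C_0$ if necessary, there is an event of probability at least $1-\alpha/2$ on which
$$|\bar m_j-\mu_j|\le\omega\sigma_j,\qquad \sigma_j\le N_j\le\nu\sigma_j\qquad\text{for all }j.\tag{7}$$
Here $\nu=16d$, and $\omega$ is a known rational of order $\sqrt{(d+\rho)/n}$. Split the remaining observations into $T_0$ folds of size $n'=\lfloor n/(2T_0)\rfloor$. Let $\Delta$ be a rational between one and two times $\sqrt{8d^2T_0\chi/(\alpha n')}$.

*One step.* Let $E$ have center $c$. Rescaling conjugate semi-axes of $E$ gives rational vectors $b_1,\dots,b_d$ such that the $2d$ points $p=c\pm b_i$ lie in $E'$, and their convex hull $\mathcal X$ satisfies
$$E\subseteq c+R(\mathcal X-c),\qquad R=4d^2.$$
Consequently, an affine function or a seminorm that is bounded by $s$ in absolute value at these points is bounded by $(1+R)s$ on $E$.

If some $p\notin D$, return the normal of a constraint of $D$ that it violates. Otherwise let $s_j=\max_pN_j(p)$. Under (7) every $s_j$ is positive; if one is zero, accept. Solve the linear programs
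$$w_j=\max\{\bar m_j(\theta)/s_j:\ \theta\in\mathcal X,\ \bar m_j(\theta)\ge2\omega N_j(\theta)\},$$
setting $w_j=0$ if the program is infeasible. Write a maximizer as a convex combination $\theta^j=\sum_p\pi_{jp}\,p$, chosen arbitrarily if there is none. Form the aggregated moments
$$A_p(W,\theta)=\sum_j\frac{w_j\pi_{jp}}{s_j}\,m_j(W,\theta),$$
and let $\bar A_p$ be their averages in a fresh fold. If
$$\bar A_p(p)>2(1+R)\Delta\|w\|\tag{8}$$
for some $p$, return the gradient of $\bar A_p$, or reject if that gradient is zero. If (8) fails for every $p$, accept. Reject if the volume falls below $\zeta^d$.

Under (7), the standard deviation of $A_p(W,p')$ is at most $\sqrt\chi\,\|w\|$ for all $4d^2$ pairs $(p,p')$. Apply Chebyshev's inequality conditionally on the past at each step. With probability at least $1-\alpha$, both (7) and the following hold at every step:
$$|\bar A_p(p')-E_PA_p(W,p')|\le\Delta\|w\|\qquad\text{for all }p,p'.\tag{9}$$
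We work on this event. Note that $\mu_j$ and $\sigma_j$ are $L$-Lipschitz in the sup norm, and that $L\zeta\le\sigma_j/n$ on $\Theta$.

*Validity.* Suppose $\theta^0\in\Theta_I(P,0)$ has $\theta_1^0=\psi$. The set $\mathcal K=\{\theta\in\Theta:\|\theta-\theta^0\|_\infty\le\zeta\}$ lies in $D$ and has volume at least $\zeta^d$. On it, $\mu_j\le\sigma_j/n$. If $\mathcal K\subseteq E$, then for $\theta\in\mathcal K$,
$$E_PA_p(W,\theta)\le(1+R)\|w\|_1/n\le(1+R)\Delta\|w\|,$$
because $\sqrt k/n\le1/\sqrt n\le\Delta$. By (9), $\bar A_p\le2(1+R)\Delta\|w\|$ on $\mathcal K$. So every returned vector strictly separates $\mathcal K$ from a point of $E'$, and (8) cannot occur with a zero gradient. By induction every ellipsoid contains $\mathcal K$, and the procedure does not reject.

*Tolerance.* Put
$$\tau'=4\nu\omega+32\nu d(4+2R)\sqrt k\,\Delta,$$
and suppose $\psi\notin\Psi_I(P,4\tau')$. By the Lipschitz bounds, each $\theta\in D$ has $\mu_j(\theta)>\tau'\sigma_j(\theta)$ for some $j$. Consider a step with $\mathcal X\subseteq D$. By (7), each $\theta\in\mathcal X$ has an index $j$ with
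$$\bar m_j(\theta)\ge\frac{\tau'}{2\nu}N_j(\theta)\ge2\omega N_j(\theta),\qquad\text{and hence}\qquad w_js_j\ge\frac{\tau'}{2\nu}N_j(\theta)>0.\tag{10}$$

Choose affine $\varphi_j$ with $|\varphi_j|\le N_j$ and $\max_{\mathcal X}|\varphi_j|=s_j$, by fixing the signs in $N_j$ at a maximizing vertex. Let $h_j=\max_i|\varphi_j(c+b_i)-\varphi_j(c)|$, so that $|\varphi_j(c)|+h_j=s_j$. If $h_j<s_j/4$, then $|\varphi_j|\ge s_j/2$ on $\mathcal X$. Apply (2) to the other indices, with $y=c$, with $v_j$ the $b_i$ that attains $h_j$, and with weights $w_j/\|w\|_1$. This gives $\theta\in\mathcal X$ with
$$N_j(\theta)\ge\frac{w_js_j}{4\|w\|_1}\qquad\text{for all }j.$$
Comparing with (10) yields $\|w\|_1\ge\tau'/(8\nu)$. Hence $\|w\|\ge\tau'/(8\nu\sqrt k)\ge4d(4+2R)\Delta$.

Whenever $w_j>0$, (7) and the constraint defining $w_j$ give $\mu_j(\theta^j)\ge w_js_j/2$. By linearity,
$$\sum_pE_PA_p(W,p)=\sum_j\frac{w_j}{s_j}\mu_j(\theta^j)\ge\tfrac12\|w\|^2.$$
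So some $p$ has $E_PA_p(W,p)\ge\|w\|^2/(4d)\ge(4+2R)\Delta\|w\|$, and (9) implies (8). The procedure never accepts, and therefore rejects. The tolerance $4\sqrt n\,\tau'$ has the stated form, since $n'\ge n/(4T_0)$ and $k\le n$.

**Part (ii).** Use $H$, $M$ and the functions $g_j$ of Section A.4, with $N=v$ and $M=v^{\lceil5/\epsilon\rceil}$. Let $Z$ be uniform on the $k_0=H(2M+1)$ indices $j$, so that $k=2k_0$, and take $n=k^4$. Let $V$ and $V'$ be signs that are independent given $Z$, with $V'$ fair. Define
$$X=(1,\,-V\nabla g_Z),\qquad Y=Vg_Z(0)+V',$$
so that $Y-X^\top\theta=-\theta_1+Vg_Z(x)+V'$. Under $P$, $V$ is also fair.

The design belongs to the stated class whenever $|E[V\mid Z]|\le1/2$. Indeed, a centered linear function of $a_j(W)$ is the centered version of
$$\mathbb 1\{Z=j\}\big(c_0+c_1(V-E[V\mid Z])+c_2V'\big).$$
It has variance at least $\|c\|^2/k$ and is bounded by $2.1\|c\|$, so $r=3$ and $K=3\sqrt k$ are admissible. Also $\sigma_j^2\ge1/k_0$ and $\|a_j(W)\|_1\le2+3G^2M\le k$, so $L=k$ is admissible.

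Under $P$ the moments have means $\mp\theta_1/k_0$, so $\Psi_I(P)=\{0\}$. For a non-colorable graph, each $x$ has $|g_j(x)|\le1/2$ for some $j$, and then $\sigma_j^2\le9/(4k_0)$. Thus $\Psi_I(P,t)\subseteq[-2t\sqrt k,\,2t\sqrt k]$. Put
$$\psi=\frac M{H\sqrt n}\ge\frac k{6H^2\sqrt n}.$$
Since $H^2=o(k^\epsilon)$, this lies outside $\Psi_I(P,k^{1/2-\epsilon}/\sqrt n)$ for large $v$.

For a colorable graph, define $Q$ by $E_Q[V\mid Z=j]=\psi/g_j(x^*)$, which is at most $1/(H\sqrt n)$ in absolute value. Then $E_Q[Y-X^\top(\psi,x^*)\mid Z]=0$, so $\psi\in\Psi_I(Q)$. The divergence between the two samples is at most $1/H^2$. A sample from $P$ can be drawn in polynomial time, with negligible error, by rejection sampling. The reduction in Section A.4 now applies unchanged. ∎

### A.6 Proof of Proposition 1

Work on the event, of probability at least $1-1/n$, that $\Gamma=9\sqrt r$ is admissible. Let $z$ be feasible for the upper program at $\psi_n$, and let $y$ be any piece in (1). Write the $(\theta,\lambda)$-part of $y$ as $\lambda_y(\theta_y,1)$, with $\lambda_y\in[0,1]$, $\theta_y\in\Theta$ and $\theta_{y,1}\ge\psi_n$.

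The $t$-coordinates of $y$ are bounded by those of $z$. By (3) and the definition of $\mathcal C$, we get $\lambda_y\mu_j(\theta_y)\le\omega_n$ for all $j$, where $0<\omega_n=O_p(n^{-1/2})$ does not depend on $y$.

If $\lambda_y\ge\sqrt{\omega_n}$, then $\mu_j(\theta_y)\le\sqrt{\omega_n}$ for all $j$. Compactness and the uniqueness of $\theta^*$ then place $\theta_y$ within $o_p(1)$ of $\theta^*$. Otherwise $\lambda_y$ is itself $o_p(1)$. In both cases $\lambda_y\|\theta_y-\theta^*\|=o_p(1)$, uniformly over the pieces.

It follows that the $\theta$-part $\theta_z$ of $z$ converges in probability to $\theta^*$. The equality in (3), together with $\sum_b\beta_{jb}\le\Gamma$, gives
$$\sum_bt_{jb}(z)\le S_j(\theta^*)+o_p(1).$$
Now $S_j(\hat\theta)=\hat\sigma_j(\hat\theta)$, and $S_j\le\Gamma\hat\sigma_j$ as seminorms. Hence $S_j(\theta^*)=\sigma_j(\theta^*)+o_p(1)$. Since $\sigma_j(\theta^*)>0$, with probability tending to one
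$$\bar m_j(\theta_z)\le(1+\epsilon)\,\tau\,\hat\sigma_j(\theta_z)\qquad\text{for all }j.$$
As $\theta_{z,1}\ge\psi_n$, this implies $\psi_n\le\sup T_n((1+\epsilon)\kappa)$. ∎
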